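\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\zq}{{\mathbb Q}}
\newcommand{\slzti}{SL_2({\mathbb Z}[t,t^{-1}])}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title{The integral homology of $\slzti$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute $H_n(\slzti;\zz)$ for every $n$. This settles a conjecture of Knudson: the group is not finitely generated, and even has infinite rank, for all $n\ge 2$, but it is finite for $n=1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{knudson}, Knudson answered a question of Bux and Wortman \cite{bux} by showing that $H_2(\slzti;\zz)$ is not finitely generated. This sharpened the theorem of Krsti\'c and McCool \cite{krstic} that $\slzti$ has no finite presentation. Cobb \cite{cobb} later proved that $H^2(\slzti;\zq)$ is infinite-dimensional. Knudson also conjectured a positive answer to the following question.

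\begin{enumerate}
\item[] Is $H_n(\slzti;\zz)$ infinitely generated for every $n\ge 1$?
\end{enumerate}

We settle this by calculating all of these groups. Write $X^{(\infty)}$ for the direct sum of a countably infinite number of copies of $X$.

\medskip

\noindent {\bf Theorem \ref{main}}. {\em There are isomorphisms}
$$H_n(\slzti;\zz)\cong\begin{cases}
\zz/12\oplus\zz/6 & n=1\\
\zz^{(\infty)} & n=2\\
\zz^{(\infty)}\oplus(\zz/2)^{(\infty)}\oplus\zz/12\oplus\zz/6 & n\ge 3\text{ odd}\\
\zz^{(\infty)}\oplus(\zz/2)^{(\infty)} & n\ge 4\text{ even.}
\end{cases}$$

\medskip

So the conjecture holds for $n\ge 2$ and fails for $n=1$. The calculation in degree one rests on the next result.

\medskip

\noindent {\bf Theorem \ref{elementary}}. {\em The group $\slzti$ is generated by elementary matrices}.

\medskip

Theorem \ref{elementary} has been announced by Abramenko and Bux; see the introduction of \cite{abramenko}, where their paper is listed as in preparation. Priority for the statement is theirs. We have not seen their argument, and we give a complete proof here. Some explicit families of matrices were earlier shown to be elementary by Zaremsky and Rost \cite{rost}.

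Both proofs use two kinds of objects in $\zq[t,t^{-1}]^2$: the \emph{cusps}, which are the rank one summands, and the \emph{frames}, which are the $\zq$-spans of bases. Each frame has a positive integer level, equal to $1$ when the frame contains a basis of $\zz[t,t^{-1}]^2$. We prove Theorem \ref{elementary} by lowering the level of a chain of frames with the help of Minkowski's theorem, much as Ash and Rudolph \cite{ash} reduce modular symbols. Most of the work concerns frames at which Minkowski's theorem gives no immediate decrease. For Theorem \ref{main} we resolve the Steinberg module by means of frames. Since the stabilizers of frames are virtually free, the homology in high degrees comes, up to finite groups, from the cusps and the center. The idea of isolating the contribution of the cusps appears for function rings over fields in \cite{stuhler,knudson1,wendt}, and in degree two in \cite{cobb}.

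\section{Frames and Cusps}\label{frames}

Put $A=\zz[t,t^{-1}]$, $R=\zq[t,t^{-1}]$, $M=A^2$, $V=R^2$ and $\Gamma=SL_2(A)$. Let $\epsilon_1,\epsilon_2$ be the standard basis. Write $u\wedge v\in R$ for the determinant of $u,v\in V$. If $u\wedge v=qt^k$ with $q\in\zq$, set $|u\wedge v|=|q|$.

A \emph{cusp} is a rank one direct summand $c$ of the $R$-module $V$. As $A$ is factorial, $c\cap M=As$ for a vector $s=(f,g)$ with coprime entries. We call $s$ a \emph{generator} of $c$; it is unique up to $\pm t^k$. The ring $A/(f,g)$ is finitely generated and has dimension at most zero, so it is finite. Hence
\begin{equation}\label{order}
t^k-1\in (f,g)\quad\text{for some } k\ge 1.
\end{equation}

A \emph{$t$-lattice} is the $\zq[t]$-span $P$ of an $R$-basis of $V$. The $t$-lattices, taken up to powers of $t$, are the vertices of the Bruhat--Tits tree of $\zq(t)$ at $t=0$ \cite[II.1]{serre}. The neighbors of $P$ are the lattices strictly between $tP$ and $P$, so the edges at $P$ correspond to the lines in $P/tP$. Let $L(P)$ be the image of $M\cap P$ in $P/tP$.

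Every $P$ has an \emph{adapted basis}, that is, a $\zq[t]$-basis $m_1,m_2$ which is also an $A$-basis of $M$. Indeed, $\zq[t]^2$ has one, the tree is connected, and if $m_1,m_2$ is adapted to $P$, then after a change of basis in $GL_2(\zz)$ any given neighbor of $P$ has the basis $m_1,tm_2$. The images of an adapted basis form a $\zz$-basis of $L(P)$.

Given $c$ and $P$, choose a generator $s$ of $c$ in $P\setminus tP$. Its image in $L(P)$ is a positive integer $a(c,P)$ times a primitive vector. The \emph{parent} of $P$ toward $c$ is the neighbor $P^c=\zq[t]s+tP$. Iterating gives the \emph{ancestors} of $P$.

\begin{lemma}\label{content}
{\rm (i)} $a(c,P^c)$ divides $a(c,P)$, and $a(c,\cdot)=1$ on all sufficiently remote ancestors of $P$.

{\rm (ii)} $P$ is the parent of a lattice $P'$ with $a(c,P')=a(c,P)$.

{\rm (iii)} If generators $s,s'$ of $c,c'$ form a basis of $P$, then $a(c,P)\,a(c',P^c)=|s\wedge s'|$.
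\end{lemma}

\begin{proof}
Let $a=a(c,P)$. Choose an adapted basis with $s=fm_1+gm_2$, $f(0)=a$ and $g(0)=0$. Then $m_1,tm_2$ is adapted to $P^c$, and $a(c,P^c)=\gcd(a,(g/t)(0))$ divides $a$. If it equals $a$, write $g/t=nf+g_1$ with $n\in\zz$ and $g_1(0)=0$. Then $s=f(m_1+ntm_2)+g_1tm_2$, and we are in the same situation with $(f,g_1)$ in place of $(f,g)$. If this continues forever, then $f$ divides $g$ in $\zz[[t]]$. By (\ref{order}), $f$ then divides some $t^j(t^k-1)$ in $\zz[[t]]$, so $a=1$. This proves (i).

For (ii), take the lattice with basis $m_1,t^{-1}m_2$. For (iii), write $s'=f'm_1+g'm_2$. Then $|s\wedge s'|=a|g'(0)|$, and the expression $ts'=(tf')m_1+g'(tm_2)$ shows that $a(c',P^c)=|g'(0)|$.
\end{proof}

All of this applies with $t^{-1}$ in place of $t$. For a $t^{-1}$-lattice $Q$ we write $L(Q)\subset Q/t^{-1}Q$ and $b(c,Q)$ for the corresponding lattice and integer.

A \emph{frame} is the $\zq$-span $W=\langle u,v\rangle$ of an $R$-basis of $V$, where $W$ and $t^kW$ are regarded as the same frame. We have $V=\bigoplus_k t^kW$, and $|u\wedge v|$ measures area in $W$. The \emph{cusps of $W$} are the cusps that meet $W$ nontrivially. They correspond to the lines in $W$, and each has a generator in $W$.

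A frame spans a $t$-lattice $W[t]$ and a $t^{-1}$-lattice $W[t^{-1}]$. Taking constant terms, we regard
$$L_+(W)=L(W[t]),\qquad L_-(W)=L(W[t^{-1}])$$
as lattices in $W$. Adapted bases show that both have covolume $1$. For a cusp $c$ of $W$ with generator $s\in W$, put $a(c,W)=a(c,W[t])$ and $b(c,W)=b(c,W[t^{-1}])$. Thus $s/a(c,W)$ is primitive in $L_+(W)$, and $s/b(c,W)$ is primitive in $L_-(W)$. The \emph{level} of $W$ is the index
$$\nu(W)=\bigl[M:(M\cap W[t])+(M\cap t^{-1}W[t^{-1}])\bigr].$$

\begin{lemma}\label{level}
{\rm (i)} $\nu(W)$ is finite. It equals $1$ if and only if $W$ contains an $A$-basis of $M$.

{\rm (ii)} If $W=\langle e,e'\rangle$ with $e$ primitive in $L_+(W)$ and $e'$ primitive in $L_-(W)$, then $\nu(\langle e,te'\rangle)=|e\wedge e'|\,\nu(W)$.
\end{lemma}

\begin{proof}
Put $P=W[t]$ and $U=t^{-1}W[t^{-1}]$, so that $V=P\oplus U$. All but finitely many of the vectors $t^k\epsilon_i$ lie in $P$ or in $U$. So the quotient defining $\nu(W)$ is a finitely generated torsion group. If it is trivial, then $M=(M\cap tP)\oplus(M\cap tU)$, and the constant term of any element of $M\cap P$ lies in $M$. Hence $L_+(W)\subset M$, and a basis of $L_+(W)$ is an $A$-basis of $M$ because it has area $1$. The converse is clear.

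For (ii), let $P',U'$ be the corresponding spaces for $\langle e,te'\rangle$. Then $P=P'\oplus\zq e'$ and $U'=U\oplus\zq e'$. Let $\pi:V\to\zq$ be the coefficient of $e'$ in the constant term; its kernel is $P'\oplus U$. The group $H=M/((M\cap P')+(M\cap U))$ is finitely generated, and $\pi$ induces a map $H\to\zq$ with finite kernel. The two levels are the indices in $H$ of the images of $M\cap P$ and $M\cap U'$. These images are mapped injectively by $\pi$ onto $\pi(L_+(W))=|e\wedge e'|^{-1}\zz$ and $\pi(L_-(W)\cap\zq e')=\zz$, respectively. The formula follows.
\end{proof}

Let $c\ne c'$ be cusps of $W$ with generators $s,s'\in W$. We use the notation
$$D=|s\wedge s'|,\quad W_n=\langle s,t^ns'\rangle,\quad \alpha_n=a(c,W_n),\quad \beta_n=b(c',W_n).$$
Up to powers of $t$, the lattice $W_{n+1}[t]$ is the parent of $W_n[t]$ toward $c$, and $W_{n+1}[t^{-1}]$ is the parent of $W_n[t^{-1}]$ toward $c'$. So $\alpha_n$ and $\beta_n$ are nonincreasing and eventually equal to $1$. Lemmas \ref{content}(iii) and \ref{level}(ii) give
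\begin{equation}\label{shift}
a(c',W_{n+1})=\frac{D}{\alpha_n},\qquad b(c,W_{n+1})=\frac{D}{\beta_n},\qquad \frac{\nu(W_{n+1})}{\nu(W_n)}=\frac{D}{\alpha_n\beta_n}.
\end{equation}

Say that a cusp $c$ of $W$ is \emph{tight} at $W$ if $a(c,W)=b(c,W)=1$. Two frames are \emph{adjacent at $c$} if they have the form $\langle s,v\rangle$ and $\langle s,tv\rangle$, with $s$ a generator of $c$.

\begin{lemma}\label{tight}
The frames at which $c$ is tight are exactly those of least level among the frames having $c$ as a cusp. Any two of them are joined by a chain of such frames in which consecutive terms are adjacent at $c$.
\end{lemma}

\begin{proof}
Fix a generator $s$ and a vector $w\in V$ with $s\wedge w=1$. Let $T_+$ be the set of $t$-lattices with a basis $s,\,t^kw+\chi s$. Here $k\in\zz$ is the \emph{height}, and $\chi\in R$ is determined modulo $\zq[t]$. Define $T_-$ in the same way using $t^{-1}$-lattices. Passing to the parent toward $c$ sends $(k,\chi)$ to $(k+1,t\chi)$ in $T_+$ and to $(k-1,t^{-1}\chi)$ in $T_-$. In each set, any two elements have a common ancestor.

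The frames having $c$ as a cusp are the $\langle s,t^kw+\chi s\rangle$ with $\chi\in R/\zq$. Since $R/\zq\cong R/\zq[t]\times R/\zq[t^{-1}]$, they correspond bijectively to the pairs $(P,Q)\in T_+\times T_-$ of equal height. Suppose that $(P,Q)$ and $(P',Q')$ are such pairs, that $P'$ is the parent of $P$, and that $Q$ is the parent of $Q'$. Because $R=\zq[t]\oplus t^{-1}\zq[t^{-1}]$, there is a vector $v$ such that $s,v$ is a basis of $P$ and $s,tv$ is a basis of $Q'$. The two frames are then $\langle s,v\rangle$ and $\langle s,tv\rangle$, and by (\ref{shift}) the ratio of the second level to the first is $b(c,Q')/a(c,P)$.

Let $S_\pm\subset T_\pm$ be nonempty subsets that are closed under taking parents, and in which every element is the parent of another. Then the steps just described, and their inverses, connect any two pairs $(P_1,Q_1)$, $(P_2,Q_2)$ of equal height within $S_+\times S_-$. To see this, move the first coordinate up to a common ancestor of $P_1$ and $P_2$, while the second descends in $S_-$. Next move the first coordinate down through $P_2$, and further in $S_+$, until the second has become an ancestor of $Q_2$. Finally move the second coordinate down to $Q_2$, which returns the first to $P_2$.

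By Lemma \ref{content}, this applies to the subsets defined by $a(c,\cdot)=1$ and $b(c,\cdot)=1$. Thus tight frames exist and are connected as claimed. It also applies to $T_\pm$. Let $z(P)$ be the product of the values of $a(c,\cdot)$ on $P$ and all its ancestors, and define $z(Q)$ likewise using $b$. The ratio computed above shows that $\nu/(z(P)z(Q))$ is unchanged by each step, so it is constant. As $z(P)z(Q)=1$ exactly for the tight frames, these are the frames of least level.
\end{proof}

The last lemma of this section says that $M$ can be recognized along a single line of the tree.

\begin{lemma}\label{rigid}
Let $M'$ be the $A$-span of an $R$-basis of $V$, and define $L'(Q)$ as we defined $L(Q)$, using $M'$ in place of $M$. Suppose that there is a bi-infinite path $(Q_n)_{n\in\zz}$ in the tree of $t^{-1}$-lattices with the following property. For each $n$ we have $L(Q_n)=L'(Q_n)$, and the lines corresponding to the two edges of the path at $Q_n$ are spanned by the two vectors of a basis of $L(Q_n)$. Then $M'=M$.
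\end{lemma}

\begin{proof}
Put $x=t^{-1}$ and choose representatives with $xQ_n\subset Q_{n+1}\subset Q_n$. By hypothesis, $Q_0$ has an adapted basis $\mu,\mu'$ such that $\mu,x^n\mu'$ is a basis of $Q_n$ for $|n|\le 1$. Suppose that this holds for $|n|\le k$. At $Q_k$, the edge to $Q_{k-1}$ is the line of $x^k\mu'$. So the edge to $Q_{k+1}$ is the line of $\mu+jx^k\mu'$ for some $j\in\zz$. Replace $\mu$ by this vector, and then similarly replace $\mu'$ by a suitable $\mu'+j'x^k\mu$. The statement now holds for $|n|\le k+1$.

In the $x$-adic limit we get a basis $\mu,\mu'$ of $M\otimes_A\zz((x))$ such that the completion of $Q_n$ is $\zq[[x]]\mu\oplus\zq[[x]]x^n\mu'$ for all $n$. In the same way we get a basis $\lambda,\lambda'$ of $M'\otimes_A\zz((x))$, which we may take to have the same images in $Q_0/xQ_0$. The intersection of the completions of the $Q_n$ for $n\ge0$ is $\zq[[x]]\mu=\zq[[x]]\lambda$. So $\lambda=\phi\mu$ with $\phi\in1+x\zq[[x]]$.

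There is an integer $d>0$ with $dM\subset M'$ and $dM'\subset M$, so $\phi$ and $\phi^{-1}$ have bounded denominators. On such series the least $p$-adic valuation of a coefficient is additive under products, by Gauss's lemma. It is at most $0$ for both $\phi$ and $\phi^{-1}$, hence equal to $0$ for both. Thus $\phi$ is a unit of $\zz[[x]]$. The same argument applies to $\lambda'$ and $\mu'$. Therefore $M\otimes_A\zz((x))=M'\otimes_A\zz((x))$, and intersecting with $V$ gives $M=M'$.
\end{proof}

\section{Elementary Matrices}\label{generation}

Write $x_{12}(f)$ and $x_{21}(f)$ for the elementary matrices, and $E_2(A)$ for the group they generate.

\begin{theorem}\label{elementary}
$\slzti=E_2(\zz[t,t^{-1}])$.
\end{theorem}

The proof is an induction on the level. Fix $N\ge2$. Write $c\sim c'$ if $c$ and $c'$ are joined by a chain of cusps in which any two consecutive terms are cusps of a common frame of level less than $N$.

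\begin{proposition}\label{peak}
Let $W$ be a frame of level $N$. At least two cusps of $W$ are not tight at $W$, and all such cusps are equivalent under $\sim$.
\end{proposition}

\begin{proof}
The \emph{Farey graph} of $L_+(W)$ has the cusps of $W$ as its vertices. Two cusps are joined when their primitive vectors form a basis of $L_+(W)$. This graph is connected, and the neighbors of each vertex form a bi-infinite path. So if we delete a set of pairwise nonadjacent vertices, what remains is infinite and connected. The tight cusps form such a set: two adjacent ones would have generators in $W$ forming a basis of $M$, whereas $N>1$. This gives the first assertion.

Call a cusp $c$ \emph{unbalanced} at $W$ if $a(c,W)\ne b(c,W)$. Call $W$ unbalanced if it has such a cusp, that is, if $L_+(W)\ne L_-(W)$. The next three steps apply to all frames of level $N$.

\medskip

\noindent{\em Step 1. If $W$ is unbalanced, then its unbalanced cusps lie in a single class $\kappa(W)$.}

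Two balanced cusps cannot be adjacent in the Farey graph. Otherwise $L_+(W)\subset L_-(W)$, and these lattices have the same covolume. So it is enough to show that $Re_1\sim Re_2$ when $e_1,e_2$ is a basis of $L_+(W)$ and both cusps are unbalanced.

Use $e_1,e_2$ as coordinates. We claim that $L_-(W)$ has a nonzero point in the open square $(-1,1)^2$. Minkowski's linear forms theorem \cite[Ch.~III]{cassels} says that a lattice of covolume $1$ has a nonzero point $(x,y)$ with $|x|\le1$ and $|y|<1$, and likewise with $x$ and $y$ exchanged. If the claim fails, we obtain points $(1,y)$ and $(x,1)$ of $L_-(W)$ with $|x|,|y|<1$. Their determinant $1-xy$ is an integer, so $xy=0$. Then $e_1$ or $e_2$ lies in $L_-(W)$, and it is primitive there because the open square contains no nonzero lattice point. This contradicts the assumption that both cusps are unbalanced.

So there is a primitive $u\in L_-(W)$ with $|e_i\wedge u|<1$ for $i=1,2$. For each $i$, either $Ru=Re_i$, or $\langle e_i,tu\rangle$ is a frame of level less than $N$ by Lemma \ref{level}(ii). Hence $Re_1\sim Ru\sim Re_2$.

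\medskip

\noindent{\em Step 2. If $W$ is unbalanced, then every cusp of $W$ that is not tight lies in $\kappa(W)$.}

Call $(c,W)$ \emph{critical} if $W$ is an unbalanced frame of level $N$ and $a(c,W)=b(c,W)>1$. Its \emph{depth} is the least $j$ such that $a(c,\cdot)$ is smaller on the $j$th ancestor of $W[t]$ toward $c$ than on $W[t]$. This is finite by Lemma \ref{content}(i). Call a critical pair \emph{bad} if $c\notin\kappa(W)$. Suppose that bad pairs exist, and let $j$ be their least depth. A \emph{bad basis} is an ordered basis $(e,e')$ of some $L_-(W)$ such that $(Re,W)$ is bad of depth $j$. We show:
\begin{enumerate}
\item[$(*)$] If $(e,e')$ is a bad basis, then $L_-(\langle e,t^ne'\rangle)=\zz e\oplus\zz t^ne'$ for $0\le n\le j$, and $(t^je',e)$ is a bad basis.
\end{enumerate}

Let $c=Re$ and $c'=Re'$ have generators $me$ and $m'e'$ with $m,m'>0$. In the notation of (\ref{shift}) we have $\alpha_0=m>1$, $\beta_0=m'$ and $D=mm'$. The cusp $c'$ is unbalanced at $W$, since otherwise both $e$ and $e'$ would lie in $L_+(W)$. So $c'\in\kappa(W)$ and $c\not\sim c'$. Let $k\ge1$ be least with $(\alpha_k,\beta_k)\ne(m,m')$. Then $k\le j$, and (\ref{shift}) gives
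\begin{equation}\label{plateau}
\nu(W_n)=N,\qquad b(c,W_n)=m,\qquad a(c',W_n)=m'\qquad(1\le n\le k).
\end{equation}

Suppose that $\beta_k\ne m'$. Then $c'$ is unbalanced at $W_k$, so $c'\in\kappa(W_k)$. If $\alpha_k\ne m$, then $c$ is also unbalanced at $W_k$. If $\alpha_k=m$, then $(c,W_k)$ is critical of depth $j-k<j$, hence not bad. In both cases $c\in\kappa(W_k)$, contradicting $c\not\sim c'$.

Therefore $\beta_k=m'$, $\alpha_k\ne m$ and $k=j$. For $0\le n\le j$ the vectors $e$ and $t^ne'$ lie in $L_-(W_n)$ and span area $1$, which proves the first part of $(*)$. Now $c$ is unbalanced at $W_j$, so $c\in\kappa(W_j)$ and $c'\notin\kappa(W_j)$. Also $a(c',W_j)=b(c',W_j)=m'$. Up to powers of $t$, the first $j$ ancestors of $W_j[t]$ toward $c'$ are $W_{j-1}[t],\dots,W_0[t]$. By (\ref{plateau}), $a(c',\cdot)$ equals $m'$ on all but the last of these. On the last it is different from $m'$, because $c'$ is unbalanced at $W_0$, and so it is a proper divisor of $m'$. Thus $m'>1$ and $(c',W_j)$ is bad of depth $j$. This proves $(*)$.

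If $(e,e')$ is a bad basis, then so is $(e,e'+e)$, by definition. Fix one bad basis, and consider all those obtained from it by the operations
$$(e,e')\mapsto(e,e'+e),\qquad (e,e')\mapsto(t^je',e).$$
They all span the same $A$-module $M'$. To each of them attach the path $\sigma(e,e')$ with vertices $\langle e,t^ne'\rangle[t^{-1}]$, $0\le n\le j$, in the tree of $t^{-1}$-lattices. By $(*)$, we have $L=L'$ at every vertex of this path. At an interior vertex its two edges are the lines of the basis vectors $e$ and $t^ne'$.

The paths $\sigma(e,e')$ and $\sigma(e,e'+e)$ begin at the same vertex. They leave it along the lines of $e'$ and $e'+e$, which again form a basis. Moreover $\sigma(t^je',e)$ is $\sigma(e,e')$ traversed backwards. So each of these paths can be prolonged at either end by another one, and repeating this produces a bi-infinite path as in Lemma \ref{rigid}. Hence $M'=M$ and $e\in M$. This is impossible, since $me$ generates $c\cap M$ and $m>1$.

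\medskip

\noindent{\em Step 3. The case $L_+(W)=L_-(W)$.}

By the first paragraph, it suffices to treat two cusps $c,c'$ that are not tight and are adjacent in the Farey graph. They have generators $me$ and $m'e'$, where $e,e'$ is a basis of $L_\pm(W)$ and $m,m'>1$. Again $\alpha_0=m$, $\beta_0=m'$ and $D=mm'$. Let $k\ge1$ be least with $(\alpha_k,\beta_k)\ne(m,m')$. Then (\ref{plateau}) holds. So $W_k$ has level $N$, neither $c$ nor $c'$ is tight at $W_k$, and at least one of them is unbalanced there. By Step 2, $c\sim c'$.
\end{proof}

\noindent {\em Proof of Theorem \ref{elementary}}. For any frame $W$ of level $N$, let $\kappa(W)$ now denote the class of its cusps that are not tight. Call a cusp \emph{old} if it is a cusp of a frame of level less than $N$. A cusp of $W$ that is not tight is old, since it is equivalent to a different cusp. A tight cusp of $W$ is not old, by Lemma \ref{tight}.

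Label each old cusp by its $\sim$-class, and label a cusp that is tight at a frame $W$ of level $N$ by $\kappa(W)$. We check that the latter label does not depend on $W$. By Lemma \ref{tight}, it suffices to compare frames $W_0=\langle s,s'\rangle$ and $W_1=\langle s,ts'\rangle$ of level $N$, where $s,s'$ generate $c,c'$ and $c$ is tight at both. Here $D>1$ because $N>1$, and (\ref{shift}) gives $b(c',W_0)=a(c',W_1)=D$. So $c'$ is tight at neither frame, and $\kappa(W_0)=\kappa(W_1)$.

All the cusps of any one frame of level at most $N$ now carry the same label. Consequently, two old cusps that are joined through frames of level at most $N$ are joined through frames of level less than $N$. By the Euclidean algorithm in $R$, any two cusps are joined through some finite chain of frames. Descending on $N$, we find that any two cusps of level one frames are joined through level one frames.

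Let $\infty=R\epsilon_1$. A level one frame having $\infty$ as a cusp is of the form $x_{12}(f)\langle\epsilon_1,t^k\epsilon_2\rangle$ with $f\in A$. The group generated by $x_{12}(t^{-k})$ and $x_{21}(t^k)$ is transitive on the cusps of $\langle\epsilon_1,t^k\epsilon_2\rangle$. Hence, if one cusp of a level one frame lies in the orbit $E_2(A)\infty$, then they all do. It follows that $\gamma\infty\in E_2(A)\infty$ for every $\gamma\in\Gamma$. The stabilizer of $\infty$ consists of upper triangular matrices, and these lie in $E_2(A)$. Thus $\Gamma=E_2(A)$. \hfill$\qed$

\section{Homology}\label{homology}

Coefficients are integral unless they are displayed. Our main result is the following.

\begin{theorem}\label{main}
There are isomorphisms
$$H_n(\slzti)\cong\begin{cases}
\zz/12\oplus\zz/6 & n=1\\
\zz^{(\infty)} & n=2\\
\zz^{(\infty)}\oplus(\zz/2)^{(\infty)}\oplus\zz/12\oplus\zz/6 & n\ge 3\text{ odd}\\
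\zz^{(\infty)}\oplus(\zz/2)^{(\infty)} & n\ge 4\text{ even.}
\end{cases}$$
\end{theorem}

\begin{cor}
The group $H_n(\slzti)$ is finitely generated if and only if $n\le1$. Every subgroup of finite index in $\slzti$ has infinite-dimensional rational homology in every degree $n\ge2$.
\end{cor}

\begin{proof}
The first statement is immediate. By transfer, the rational homology of a subgroup of finite index maps onto that of the whole group.
\end{proof}

We first treat the quotient $G=\Gamma/C$ by the center $C=\{\pm1\}$. Put $\delta=\operatorname{diag}(1,t)$. The subgroups $SL_2(\zz)$ and $\delta SL_2(\zz)\delta^{-1}$ of $\Gamma$ give homomorphisms
$$\Gamma_0=SL_2(\zz)\ast_C SL_2(\zz)\to\Gamma,\qquad G_0=PSL_2(\zz)\ast PSL_2(\zz)\to G.$$
Recall that $H_n(SL_2(\zz))$ is $\zz/12$ for odd $n$ and $0$ for even $n>0$. For odd $n$, the group $H_n(C)=\zz/2$ injects into it. The abelianization of $SL_2(\zz)$ is generated by $x_{12}(1)$. The Mayer--Vietoris sequence \cite{brown} therefore gives
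\begin{equation}\label{gammazero}
H_n(\Gamma_0)\cong(\zz/12)^2/\langle(6,6)\rangle\cong\zz/12\oplus\zz/6\qquad(n\text{ odd}),
\end{equation}
and $H_n(\Gamma_0)=0$ for even $n>0$. Similarly, $H_n(G_0)$ is $(\zz/6)^2$ for odd $n$ and $0$ for even $n>0$.

\begin{lemma}\label{abel}
The maps $H_1(\Gamma_0)\to H_1(\Gamma)$ and $H_1(G_0)\to H_1(G)$ are isomorphisms, and $H_2(\Gamma)\to H_2(G)$ is onto.
\end{lemma}

\begin{proof}
The image of $\Gamma_0$ contains $x_{12}(1)$, $x_{12}(t^{-1})$ and the Weyl elements of both factors. It therefore contains $\operatorname{diag}(t,t^{-1})$, and hence all $x_{12}(t^n)$ and $x_{21}(t^n)$. By Theorem \ref{elementary}, the map $\Gamma_0\to\Gamma$ is onto.

Setting $t=1$ and $t=-1$ defines a homomorphism $H_1(\Gamma)\to(\zz/12)^2$. It sends the class of $x_{12}(1)^mx_{12}(t^{-1})^n$ to $(m+n,m-n)$. This vanishes only when $(m,n)$ is $(0,0)$ or $(6,6)$ modulo $12$. So $H_1(\Gamma_0)\cong H_1(\Gamma)$, and dividing by the class of $-1$ gives $H_1(G_0)\cong H_1(G)$. That class is nonzero, so the exact sequence $H_2(\Gamma)\to H_2(G)\to C\to H_1(\Gamma)$ proves the last assertion.
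\end{proof}

Next we describe the stabilizers of cusps and frames.

\begin{lemma}\label{cuspstab}
The stabilizer of a cusp $c$ in $\Gamma$ is $C\times B_c$, where $B_c\cong A\rtimes\zz$ and the generator of $\zz$ acts as multiplication by $t^{2k}$ for some $k\ge1$. For $p\ge2$, the group $H_p(B_c)\cong(\bigwedge^pA)_{\zz}$ is free abelian of infinite rank.
\end{lemma}

\begin{proof}
Let $s=(f,g)$ generate $c$. An element of the stabilizer multiplies $s$ by a unit $\pm t^n$. Let $B_c$ be the subgroup on which the sign is $+$. The elements fixing $s$ are the maps $v\mapsto v+\phi(s\wedge v)s$ with $\phi\in\zq(t)$ that preserve $M$. Since $f$ and $g$ are coprime, the condition is that $\phi\in A$. Conjugation by an element with eigenvalue $t^n$ on $s$ multiplies $\phi$ by $t^{2n}$. By (\ref{order}), for some $n\ge1$ there is a linear form $\xi:M\to A$ with $\xi(s)=t^n-t^{-n}$. The map $v\mapsto t^{-n}v+\xi(v)s$ lies in $B_c$ and has eigenvalue $t^n$ on $s$. This gives the structure of $B_c$.

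The extension yields exact sequences
$$0\to\Bigl(\bigwedge\nolimits^pA\Bigr)_{\zz}\to H_p(B_c)\to\Bigl(\bigwedge\nolimits^{p-1}A\Bigr)^{\zz}\to0,$$
where the exterior powers are taken over $\zz$. For $q\ge1$, the group $\zz$ freely permutes the basis $t^{i_1}\wedge\dots\wedge t^{i_q}$, $i_1<\dots<i_q$, of $\bigwedge^qA$. There are infinitely many orbits when $q\ge2$. The last assertion follows.
\end{proof}

\begin{lemma}\label{framestab}
The stabilizer $G_W$ of a frame $W$ embeds in $PSL_2(\zz)$ through its action on $M\cap W$. The frames of level one form two orbits, represented by frames whose stabilizers are the two factors of $G_0$. For every other frame, $G_W$ is free.
\end{lemma}

\begin{proof}
If $\gamma\in\Gamma$ and $\gamma W=t^kW$, then $k=0$ because $\det\gamma=1$. So $\gamma$ preserves the lattice $M\cap W$, which proves the first statement. Up to sign and a power of $t$, a basis of $M$ has determinant $1$ or $t$. So the two orbits of level one are those of $\langle\epsilon_1,\epsilon_2\rangle$ and $\langle\epsilon_1,t\epsilon_2\rangle$.

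Torsion-free subgroups of $PSL_2(\zz)$ are free. It remains to show that $W$ has level one if it is preserved by some $\gamma\in\Gamma$ of order $3$ or $4$. The ring $\mathcal O=\zz[\gamma]$ is a principal ideal domain, so $\mathcal O[t,t^{-1}]$ is factorial. As a module over this ring, $M$ is isomorphic to an ideal $J$ whose elements have no common factor. Such an ideal has finite index. Both $J$ and $\mathcal O[t,t^{-1}]$ are free of rank two over $A$. If the determinant of the inclusion had a prime factor $\pi$, the cokernel would have positive rank modulo $\pi$, which is impossible since $A/\pi$ is infinite. So $J$ is the whole ring, and $M=\mathcal O[t,t^{-1}]m$ for some $m\in M$.

Now $m$ generates $V$ over $(\mathcal O\otimes\zq)[t,t^{-1}]$, and so does any nonzero $w\in W$. Hence $m=\lambda t^kw$ with $\lambda\in\mathcal O\otimes\zq$. Thus $t^kW$ contains the $A$-basis $m,\gamma m$ of $M$.
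\end{proof}

Let $\St$ be the group of formal integer combinations of cusps with coefficient sum zero; this is the Steinberg module of $SL_2(\zq(t))$. Let $\St(W)\subset\St$ be the subgroup supported on the cusps of $W$.

\begin{proposition}\label{resolution}
There is an exact sequence of $G$-modules
$$0\to\Phi\to\bigoplus_W\St(W)\to\St\to0,$$
where $W$ runs over all frames and $\Phi$ is a free $\zz G$-module.
\end{proposition}

\begin{proof}
Let $T$ be the tree of $t$-lattices. Its vertices have two types, which are preserved by $G$. We orient each edge away from its vertex of the first type. The sequence in question is
$$0\to C_1(T)\otimes\St\to C_0(T)\otimes\St\to\St\to0,$$
which is exact because $T$ is a tree.

Fix a vertex $P$. Consider the bipartite graph whose vertices are all the cusps together with the frames $W$ such that $W[t]=P$, each frame being joined to its cusps. The group $SL(P)\cong SL_2(\zq[t])$ acts on this graph with a single edge as fundamental domain. The two vertex stabilizers are $B(\zq[t])$ and $SL_2(\zq)$, and the edge stabilizer is $B(\zq)$, where $B$ denotes the upper triangular subgroup. Nagao's theorem \cite[II.1.6]{serre} states that
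$$SL_2(\zq[t])=SL_2(\zq)\ast_{B(\zq)}B(\zq[t]),$$
so the graph is a tree. Therefore $\St=\bigoplus_{W[t]=P}\St(W)$. Summing over $P$ identifies $C_0(T)\otimes\St$ with $\bigoplus_W\St(W)$.

An edge leaving $P$ is a line in $P/tP$. It singles out a cusp $c_W$ of each frame $W$ with $W[t]=P$. The differences $c-c_W$, where $c\ne c_W$ is a cusp of such a frame $W$, form a basis of $\St$. So $C_1(T)\otimes\St$ has a basis permuted by $G$ and indexed by triples $(W,c_W,c)$. An element of $\Gamma$ fixing such a triple acts on $M\cap W$ with two independent eigenvectors, and is therefore $\pm1$. Hence $G$ permutes the basis freely.
\end{proof}

Define $F_0=F_1=0$ and $F_2=H_2(G)$. For $p\ge3$ put $F_p=\bigoplus_cH_p(B_c)$, where $c$ runs over representatives of the $\Gamma$-orbits of cusps.

\begin{proposition}\label{psl}
For $p\ge2$ we have $F_p\cong\zz^{(\infty)}$. For all $p$, the natural map $H_p(G_0)\oplus F_p\to H_p(G)$ is an isomorphism.
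\end{proposition}

\begin{proof}
For $p\le1$ this follows from Lemma \ref{abel}. Let $W$ be a frame. The stabilizers in $G_W$ of the cusps of $W$ are trivial or infinite cyclic, and $H_2(G_W)=0$ by Lemma \ref{framestab}. Apply Shapiro's lemma to the long exact sequence of
$$0\to\St(W)\to\zz[\text{cusps of }W]\to\zz\to0.$$
We find that $H_1(G_W;\St(W))$ embeds in a free abelian group. We also find that the connecting map $H_{p+1}(G_W)\to H_p(G_W;\St(W))$ is an isomorphism for $p\ge2$.

By Proposition \ref{resolution}, the map
$$\bigoplus_{W\bmod G}H_p(G_W;\St(W))\to H_p(G;\St)$$
is an isomorphism for $p\ge2$. For $p=1$ it is injective, and its cokernel embeds in the free abelian group $\Phi_G$. Thus $H_1(G;\St)$ is free abelian. Lemma \ref{framestab} and the naturality of connecting maps show that the composite
\begin{equation}\label{section}
H_{p+1}(G_0)\to H_{p+1}(G)\to H_p(G;\St)
\end{equation}
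is an isomorphism for $p\ge2$. In particular, $H_p(G;\St)$ is finite for $p\ge2$.

Now use the long exact sequence of $0\to\St\to\zz[\text{cusps}]\to\zz\to0$:
$$H_p(G;\St)\to\bigoplus_cH_p(B_c)\to H_p(G)\to H_{p-1}(G;\St).$$
For $p\ge2$ the first map vanishes, since its source is finite and its target is free abelian by Lemma \ref{cuspstab}. For $p\ge3$ the last map is split surjective by (\ref{section}), which gives the stated decomposition. For $p=2$ we see that $H_2(G)$ is an extension of a free abelian group by a free abelian group of infinite rank, while $H_2(G_0)=0$. All these groups are countable.
\end{proof}

\noindent {\em Proof of Theorem \ref{main}}. Every element of $F_p\subset H_p(G)$ lifts to $H_p(\Gamma)$. For $p=2$ this is Lemma \ref{abel}, and for $p\ge3$ it holds because $B_c\subset\Gamma$. Choose a basis of each $F_p$, and for each basis element choose a cycle in the normalized bar complex $C_*(\Gamma)$ representing a lift. Regard $F=\bigoplus F_p$ as a complex with zero differential. Since $C$ is central, taking shuffle products with the chosen cycles defines a chain map $F\otimes C_*(C)\to C_*(\Gamma)$. Together with $\Gamma_0\to\Gamma$ it gives a chain map
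$$\Psi:C_*(\Gamma_0)\oplus\bigl(F\otimes C_*(C)\bigr)\to C_*(\Gamma).$$

Filter $C_*(\Gamma)$ and $C_*(\Gamma_0)$ by the number of entries of a bar that lie outside $C$. These filtrations give the Lyndon--Hochschild--Serre spectral sequences of the two central extensions. Filter $F\otimes C_*(C)$ by the degree in $F$. Then $\Psi$ preserves the filtrations, and on $E^2_{p,q}$ it induces the natural map
$$H_p(G_0;H_q(C))\oplus\bigl(F_p\otimes H_q(C)\bigr)\to H_p(G;H_q(C)).$$
By Proposition \ref{psl}, the induced map $C_*(G_0)\oplus F\to C_*(G)$ is a quasi-isomorphism of complexes of free abelian groups. It remains one after tensoring with $H_q(C)$. So $\Psi$ is an isomorphism on $E^2$, and hence on homology:
\begin{equation}\label{decomposition}
H_n(\Gamma)\cong H_n(\Gamma_0)\oplus\bigoplus_{p=2}^nF_p\otimes H_{n-p}(C).
\end{equation}
Here $F_p\cong\zz^{(\infty)}$, and $H_q(C)$ is $\zz$ for $q=0$, is $\zz/2$ for odd $q$, and is $0$ otherwise. Combining this with (\ref{gammazero}) gives the result. \hfill$\qed$

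\section{Remarks}\label{remarks}

Proposition \ref{psl} also computes the homology of $G=PSL_2(\zz[t,t^{-1}])$. It is $(\zz/6)^2$ in degree $1$, it is $\zz^{(\infty)}$ in even degrees $n\ge2$, and it is $\zz^{(\infty)}\oplus(\zz/6)^2$ in odd degrees $n\ge3$. For $n\ge3$, formula (\ref{decomposition}) gives
$$H_n(\Gamma;\zq)\cong\bigoplus_cH_n(B_c;\zq).$$
This sum has infinitely many terms, since the ideal $(f,g)$ of a generator is an invariant of the orbit of a cusp.

The part of Proposition \ref{psl} with $p\ge2$ does not use Theorem \ref{elementary}. So the fact that $H_n(\Gamma)$ has infinite rank for $n\ge2$ is independent of Section \ref{generation}. In the other direction, the proof of Lemma \ref{abel} shows that $\Gamma$ is generated by the four matrices $x_{12}(1)$, $x_{21}(1)$, $x_{12}(t^{-1})$ and $x_{21}(t)$.

Step 1 of Proposition \ref{peak} depends on the archimedean absolute value of $\zz$. Some special property of $\zz$ has to be used: if $\zz$ is replaced by a polynomial ring over a field, then Theorem \ref{elementary} is false \cite{chu}.

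In degree two we have determined the isomorphism type of the homology, but not an explicit basis. The quotient of $H_2(G)$ by $\bigoplus_cH_2(B_c)$ is a subgroup of the free abelian group $H_1(G;\St)$, and we leave its description open.

\end{document}
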